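# Solving Two-Team Zero-Sum Markov Games: A Monotone Value for Nonconvex–Nonconcave Min-Max Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

We study stationary Nash equilibria of discounted zero-sum Markov games between two teams of independently randomizing agents. Efficient algorithms were known when one team is a single adversary (Kalogiannis et al., 2023, 2024). We remove this restriction. For any fixed number of agents and actions, a stationary $\epsilon$-Markov perfect equilibrium can be computed in time polynomial in the number of states, the bit length of the game, $\log(1/\epsilon)$ and $\log(1/(1-\gamma))$. For arbitrary explicitly given games we obtain a quasi-polynomial-time approximation scheme, and we learn equilibria from trajectories with no exploration assumption. A dichotomy follows: a class of Markov games defined by linear identities among the agents' rewards is either two-team zero-sum up to scaling, or PPAD-hard already with two actions per agent.

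These results rest on a theorem about min-max optimization. The minimax equality fails for nonconvex–nonconcave objectives. Nevertheless, one can assign to every smooth objective its value at one of its first-order stationary points so that the assignment is monotone and commutes with adding constants. This assignment can replace the minimax value in Shapley's equation, which remains a contraction.

## 1 Introduction

Markov games (Shapley, 1953) are the standard model of multi-agent reinforcement learning. Under discounting they always have equilibria in stationary policies (Fink, 1964), but these are hard to find. Daskalakis, Golowich and Zhang (2023) proved PPAD-hardness for two agents with two actions each, at constant discount factor and constant accuracy; see also Jin, Muthukumar and Sidford (2023). In their instances the game played at each state is trivial. All the hardness comes from the way the states are linked.

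Much work has therefore gone into finding classes of games that avoid this barrier. Adversarial team Markov games, in which a team faces one opponent, contain both two-player zero-sum games and identical-interest games. Kalogiannis et al. (2023) showed how to compute their equilibria, and Kalogiannis, Yan and Panageas (2024) showed how to learn them. Both results need the opposing side to be a single agent. That agent faces a Markov decision process, so its problem is concave in its visitation measure.

With two agents on each side this concavity is lost, and even one-state games are PPAD-complete (Anagnostides et al., 2026). That reduction, however, uses action sets that grow with the instance. It says nothing about the typical reinforcement learning regime, in which a few agents with a few actions move through a very large state space. To our knowledge, no algorithm with subexponential dependence on the number of states was known there, even for two against two with binary actions. We address the following question.

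> *Can stationary Nash equilibria of team-versus-team Markov games be found efficiently in the number of states, or do the dynamics make these games as hard as general-sum Markov games?* $\qquad(\star)$

### 1.1 Our Contributions

Consider a game with $S$ states and discount factor $\gamma$. Let $N$ be the number of joint actions and $M$ the total number of individual actions. The game is given by explicit tables of binary length $|\Gamma|$, which includes the encoding of $\gamma$.

**Theorem 1.1** (Informal version of Theorems 3.3–3.5). *In two-team zero-sum Markov games:*

1. *A stationary $\epsilon$-Markov perfect equilibrium can be computed in time $g(N)\cdot\mathrm{poly}(|\Gamma|,\log(1/\epsilon))$, for a computable function $g$.*
2. *For fixed $\epsilon$ and $\gamma$, one can be computed in time $\mathrm{poly}(|\Gamma|)\cdot N^{O(\log M)}$.*
3. *If the game is unknown, a stationary $\epsilon$-Nash equilibrium can be learned from $\tilde O\big(S^2N/(\epsilon^3(1-\gamma)^5)\big)$ trajectories. The bound involves neither a mismatch coefficient nor the smallest initial probability.*

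Neither hypothesis of the first item can be dropped unless PPAD is tractable. The factor $g(N)$ cannot be polynomial, by the one-state hardness result above. Every class defined by linear identities among the rewards that is not two-team zero-sum is PPAD-hard with binary actions (Theorem 4.1). The second item matches the running time that support enumeration gives for one-state games.

The first item uses the recent polynomial-time algorithm for $\ell_\infty$-contractions (Fact 2.2) in one step. Ordinary value iteration can replace it, at the cost of a factor $1/(1-\gamma)$. The second and third items do not use it.

Our bounds depend on the number of joint actions, and our learning agents follow a common protocol. For a large team facing a single adversary, the results therefore complement those of Kalogiannis et al. (2024), whose agents learn independently and whose bounds are polynomial in $M$.

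### 1.2 Technical Overview

Shapley's analysis of two-player games uses three properties of the value of a matrix game. It is the payoff of an equilibrium, it is monotone in the matrix, and it commutes with adding constants. The last two make the dynamic programming operator a contraction. The first turns its fixed point into an equilibrium.

For two teams, the familiar candidates are the min-max value, the max-min value and the value with correlation inside each team. All three are monotone, but none need be an equilibrium payoff (Example B.1). An arbitrary choice of equilibrium payoff has the opposite defect, since it need not even be continuous in the game.

We show that some choice has all three properties. We first replace the objective by its saddle envelope (Grimmer et al., 2023), a smooth unconstrained function whose critical points are the equilibria. We then minimize the highest value of the envelope over all surfaces that stretch across the maximizers' coordinates. This is the construction in the saddle point theorem of Rabinowitz (1986), and it yields a critical value. The family of surfaces does not depend on the objective, so this critical value is monotone. Monotone selections of critical values are a known tool in symplectic geometry (Chaperon, 1991; Viterbo, 1992). What is new here is their use as the value of a team game, and the algorithms that follow.

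The definition ranges over an infinite-dimensional family, and we turn it into an algorithm in two ways.

- **Finding the selection.** A team game has only finitely many equilibrium payoffs. This forces every continuous selection to be one of finitely many semialgebraic functions, so a monotone one can be found by a search that depends only on the action sets.
- **Avoiding the selection.** Start with high values at all states. Lower the value of a state whenever its stage game has no approximate equilibrium with that payoff. The monotone selection appears only in the analysis, where it shows that the values cannot fall forever.

## 2 Preliminaries

**Notation.** We write $\|\cdot\|$ for the Euclidean norm, $\Delta(\mathcal A)$ for the simplex on a finite set $\mathcal A$, and $\mathbf 1$ for the all-ones vector. Inequalities and floors of vectors are taken entrywise. The notation $\tilde O$ hides logarithmic factors.

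### 2.1 Basic Definitions and Facts

Let $\mathcal X\subset\mathbb R^d$ and $\mathcal Y\subset\mathbb R^{d'}$ be nonempty, compact and convex. A function $f$ is *smooth* if it is differentiable near $\mathcal X\times\mathcal Y$ and its gradient is Lipschitz on $\mathcal X\times\mathcal Y$.

**Definition 2.1** (Stationary point). A point $(x,y)\in\mathcal X\times\mathcal Y$ is *stationary* for $f$ if, for all $(x',y')\in\mathcal X\times\mathcal Y$,
$$\langle\nabla_xf(x,y),x'-x\rangle\ge0\qquad\text{and}\qquad\langle\nabla_yf(x,y),y'-y\rangle\le0 .$$

We use two results from the literature.

**Fact 2.1** (Basu, Pollack and Roy, 2006, Chapters 2, 5 and 11).

- (a) A first-order formula over the reals with integer coefficients can be effectively converted into an equivalent quantifier-free formula. In particular, sentences are decidable.
- (b) A semialgebraic set has finitely many connected components. Two points of a component are joined within it by a continuous path that is $C^1$ outside finitely many parameter values.
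- (c) Given a formula for $E\subset\mathbb R^N\times\mathbb R$, one can compute formulas for a finite partition of $\mathbb R^N$ into connected cells $U$, and for continuous functions $\xi_{U,1}<\dots<\xi_{U,k_U}$ on each cell, with the following property. The set $E\cap(U\times\mathbb R)$ is a union of some of the graphs of these functions and some of the open bands into which the graphs cut $U\times\mathbb R$.

**Fact 2.2** (OpenAI; see Fearnley, 2026, Theorem 4.1). Let $G:[0,1]^d\to[0,1]^d$ be a contraction in $\ell_\infty$ with factor $\lambda<1$, and let $\theta>0$. A point $u$ with $\|G(u)-u\|_\infty\le\theta$ can be found with polynomially many queries to $G$ and in polynomial time, where $\lambda$ and $\theta$ are given in binary.

We apply Fact 2.2 only to a piecewise linear map that we evaluate exactly in rational arithmetic.

### 2.2 Two-Team Zero-Sum Markov Games

A *two-team zero-sum Markov game* $\Gamma$ consists of:

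- a finite state space $\mathcal S$, with $S=|\mathcal S|$;
- $n$ agents, split into *minimizers* and *maximizers*;
- finite action sets $\mathcal A_i$, with $\mathcal A=\prod_i\mathcal A_i$, $N=|\mathcal A|$ and $M=\sum_i|\mathcal A_i|$;
- a reward $r:\mathcal S\times\mathcal A\to[0,1]$, received by each maximizer and paid by each minimizer;
- transitions $\mathbb P(\cdot\mid s,a)\in\Delta(\mathcal S)$, a discount factor $\gamma\in[0,1)$, and an initial distribution $\rho$.

Either team may be empty. Agents with one action can be deleted, so we assume $|\mathcal A_i|\ge2$, which gives $M\le N$. We write $R=1/(1-\gamma)$ and take $\epsilon\in(0,1)$ throughout.

**Policies and values.** Let $\mathcal X$ and $\mathcal Y$ be the products of the simplices $\Delta(\mathcal A_i)$ over the minimizers and over the maximizers. A *stationary profile* $\pi$ assigns a point $\pi(s)\in\mathcal X\times\mathcal Y$ to each state, and all agents randomize independently. For any profile, stationary or not, let
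$$V_s(\pi)=\mathbb E_\pi\Big[\sum_{h\ge0}\gamma^hr(s_h,a_h)\,\Big|\,s_0=s\Big],\qquad V_\rho(\pi)=\mathbb E_{s\sim\rho}V_s(\pi).$$

**Definition 2.2** ($\epsilon$-NE and $\epsilon$-MPE). A profile is an *$\epsilon$-Nash equilibrium* ($\epsilon$-NE) if no maximizer can raise $V_\rho$ by more than $\epsilon$, and no minimizer can lower it by more than $\epsilon$, through a unilateral and possibly history-dependent deviation. A stationary profile is an *$\epsilon$-Markov perfect equilibrium* ($\epsilon$-MPE) if the same holds for $V_s$ at every state $s$.

**Stage games.** A tensor $Q\in\mathbb R^{\mathcal A}$ defines a one-shot game between the two teams. We write $Q(p)$ for its expectation under $p\in\mathcal X\times\mathcal Y$. This function is linear in each agent's strategy, so its stationary points are exactly the Nash equilibria of $Q$. For $v\in\mathbb R^{\mathcal S}$, the *stage game* at $s$ is
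$$Q^v_s(a)=r(s,a)+\gamma\sum_{s'}\mathbb P(s'\mid s,a)\,v(s').$$
If $v\in[0,R]^{\mathcal S}$, its entries lie in $[0,R]$.

**Definition 2.3** (Witness). A point $p\in\mathcal X\times\mathcal Y$ is a *$\delta$-witness* for $(Q,w)$ if it is a $\delta$-Nash equilibrium of $Q$ and $|Q(p)-w|\le\delta$.

The following standard lemma reduces our task to finding witnesses at all states at once.

**Lemma 2.1.** *Suppose that $\pi(s)$ is a $\delta$-witness for $(Q_s^v,v(s))$ at every state $s$. Then $\pi$ is a $3\delta R$-MPE, and $|V_s(\pi)-v(s)|\le\delta R$ for all $s$.*

## 3 Main Results

Section 3.1 gives the optimization theorem. Sections 3.2 and 3.3 apply it to computing and to learning equilibria. The proofs are in Appendices B and C.

### 3.1 A Monotone Value for Nonconvex–Nonconcave Min-Max Problems

**Theorem 3.1** (Monotone value). *There is a real-valued functional $\mathrm{val}$ on the smooth functions on $\mathcal X\times\mathcal Y$ such that:*

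1. *$\mathrm{val}(f)=f(x,y)$ for some stationary point $(x,y)$ of $f$;*
2. *if $f\le f'$ on $\mathcal X\times\mathcal Y$, then $\mathrm{val}(f)\le\mathrm{val}(f')$;*
3. *$\mathrm{val}(f+t)=\mathrm{val}(f)+t$ for every $t\in\mathbb R$;*
4. *$\max_y\min_xf\le\mathrm{val}(f)\le\min_x\max_yf$.*

By the last item, $\mathrm{val}$ agrees with the minimax value whenever that value exists.

**Definition 3.1** (Selector). A *selector* is a map $\sigma:\mathbb R^{\mathcal A}\to\mathbb R$ such that $\sigma(Q)$ is always the payoff of a Nash equilibrium of $Q$, $\sigma$ is monotone, and $\sigma(Q+t\mathbf 1)=\sigma(Q)+t$.

Theorem 3.1 shows that selectors exist. Since $Q\le Q'+\|Q-Q'\|_\infty\mathbf 1$, a selector satisfies
$$|\sigma(Q)-\sigma(Q')|\le\|Q-Q'\|_\infty,\qquad\min_aQ(a)\le\sigma(Q)\le\max_aQ(a).\tag{1}$$

**Corollary 3.2** (Shapley's theorem for two teams). *For any selector $\sigma$, the operator*
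$$(Tv)(s)=\sigma(Q_s^v)$$
*is monotone, maps $[0,R]^{\mathcal S}$ into itself, and is a $\gamma$-contraction in $\ell_\infty$. Its unique fixed point is the value vector of an exact stationary Markov perfect equilibrium.*

### 3.2 Computing Nash Equilibria in Two-Team Markov Games

Our main theorem answers $(\star)$.

**Theorem 3.3** (Main result). *There are a computable function $g$ and an algorithm that, given a two-team zero-sum Markov game $\Gamma$ with rational data and an accuracy $\epsilon$, outputs a rational stationary $\epsilon$-MPE in time*
$$g(N)\cdot\mathrm{poly}\big(|\Gamma|,\log(1/\epsilon)\big).$$
*The polynomial does not depend on $N$.*

The proof works state by state. Hence the action sets may depend on the state, with $N$ the largest number of joint actions at any one state. In particular, the teams may be arbitrarily large if only boundedly many agents move at each state.

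The function $g$ comes from quantifier elimination and grows very fast. Our second algorithm is elementary and handles large stage games. Call a point of $\mathcal X\times\mathcal Y$ *$k$-uniform* if all its probabilities are multiples of $1/k$.

> **Algorithm 1** (Value Descent). Input: $\Gamma$ and $\epsilon$.
>
> 1. Set $\delta=\epsilon(1-\gamma)/6$ and $k=\big\lceil18\lceil\log_2(2M+2)\rceil/(\epsilon^2(1-\gamma)^4)\big\rceil$.
> 2. Set $v(s)\leftarrow R$ for every state $s$.
> 3. While some state $s$ has no $k$-uniform $2\delta$-witness for $(Q_s^v,v(s))$, take the first such state and set $v(s)\leftarrow v(s)-\delta$.
> 4. At every state $s$, output the first $k$-uniform $2\delta$-witness for $(Q_s^v,v(s))$.

**Theorem 3.4** (Approximation scheme). *Algorithm 1 stops after at most $6S/(\epsilon(1-\gamma)^2)$ decrements and outputs a stationary $\epsilon$-MPE. It is deterministic and runs in time*
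$$\mathrm{poly}\big(|\Gamma|,1/\epsilon,R\big)\cdot\min\{N^k,(k+1)^M\}.$$

The running time is quasi-polynomial in $|\Gamma|$ for fixed $\epsilon$ and $\gamma$. It is polynomial in $|\Gamma|$, $1/\epsilon$ and $R$ for fixed action sets. A bound polynomial in both $|\Gamma|$ and $1/\epsilon$ for all action sets would solve a PPAD-complete problem, even with one state and two agents per team (Anagnostides et al., 2026, Theorem 5.4).

### 3.3 Learning Nash Equilibria from Trajectories

Now suppose the agents know $\mathcal S$, the teams, the action sets and $\gamma$, but not $r$, $\mathbb P$ or $\rho$. They play episodes of $H$ steps, each starting from $\rho$. An agent observes the states and its own reward. It does not observe the other agents' actions, and there are no messages and no shared randomness.

Every agent runs the same deterministic procedure on these observations, so each can work out which joint action is being played. The exploration phase follows Kearns and Singh (2002) and Brafman and Tennenholtz (2002). Such model-based methods need an efficient planner, which Theorem 3.4 now supplies.

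> **Algorithm 2** (Explore, then Descend). Input: $\epsilon$ and a failure probability $\beta$.
>
> 1. Set $\tau=\epsilon(1-\gamma)/16$ and $H=\lceil R\ln(1/\tau)\rceil$. Set $K=\lceil(H/\tau)^2(S+\ln(2SN/\beta))\rceil$ and $L=\lceil\tau^{-1}\ln(2(SNK+1)/\beta)\rceil$.
> 2. Call a pair $(s,a)$ *known* once it has been played $K$ times. In the empirical game $\hat\Gamma$, a known pair has its observed reward and the empirical distribution of its first $K$ successors. An unknown pair has reward $0$ and stays at $s$.
> 3. By backward induction with fixed tie-breaking, find a deterministic joint policy that maximizes, in $\hat\Gamma$ and from every initial state, the probability of playing an unknown pair within $H$ steps. Play it for one episode and update $\hat\Gamma$.
> 4. Repeat step 3 until $L$ consecutive episodes play no unknown pair.
> 5. Output the result of Algorithm 1 on $\hat\Gamma$ with accuracy $\epsilon/2$.

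**Theorem 3.5** (Learning). *For every $\rho$, Algorithm 2 plays $\tilde O\big(S^2N/(\epsilon^3(1-\gamma)^5)\big)$ episodes. With probability at least $1-\beta$, it outputs a stationary $\epsilon$-NE of $\Gamma$. Apart from one call to Algorithm 1, it runs in time polynomial in $|\Gamma|$, $1/\epsilon$, $R$ and $\log(1/\beta)$.*

## 4 A Dichotomy for General Markov Games

We now place these results among Markov games in which each agent $i$ has its own reward $r_i$. Fix $n$, a bound $A\ge2$, and a rational linear subspace $W\subset\mathbb R^n$. Let $\mathrm{MPE}(W)$ be the problem of computing a stationary $\epsilon$-MPE of an $n$-agent Markov game with at most $A$ actions per agent and
$$(r_1(s,a),\dots,r_n(s,a))\in W\cap[-1,1]^n\qquad\text{for all }(s,a).$$
The transitions are arbitrary, and $\gamma$ and $\epsilon$ are given in binary. Identical-interest, zero-sum, adversarial team and multi-team games all arise from suitable choices of $W$.

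**Theorem 4.1** (Dichotomy). *If $\dim W\le1$, then $\mathrm{MPE}(W)$ is solvable in polynomial time. If $\dim W\ge2$, it is PPAD-hard, even for $\gamma=1/2$ and a constant $\epsilon$ depending only on $W$.*

The condition $\dim W\le1$ says that the game is two-team zero-sum, up to rescaling rewards and adding indifferent agents. The tractable half is Theorem 3.3. The hard half follows directly from Daskalakis, Golowich and Zhang (2023). The proof is in Appendix D.

## 5 Conclusion and Future Work

**Conclusions.** Team games have no minimax theorem, but they have a monotone choice of equilibrium payoff, and dynamic programming needs nothing more. As a result, the difficulty of a two-team zero-sum Markov game is confined to its stage games. In general-sum games, the dynamics alone are enough to create hardness.

**Future work.** Three questions remain open.

1. Can $g(N)$ be made singly exponential?
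2. Do natural independent dynamics converge in time polynomial in $S$ when the stage games are bounded?
3. Which classes of large stage games admit a selector that can be approximated in polynomial time?

## References

- I. Anagnostides, I. Panageas, T. Sandholm, J. Yan (2026). The computational complexity of team zero-sum games. arXiv:2606.16139.
- Y. Babichenko, S. Barman, R. Peretz (2014). Simple approximate equilibria in large games. *EC*.
- S. Basu, R. Pollack, M.-F. Roy (2006). *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer.
- M. Bernasconi, M. Castiglioni, A. Celli, A. Hollender (2026). The complexity of min-max optimization for quadratic polynomials. arXiv:2606.17000.
- R. Brafman, M. Tennenholtz (2002). R-max: a general polynomial time algorithm for near-optimal reinforcement learning. *JMLR* 3.
- M. Chaperon (1991). Lois de conservation et géométrie symplectique. *C. R. Acad. Sci. Paris* 312.
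- C. Daskalakis, N. Golowich, K. Zhang (2023). The complexity of Markov equilibrium in stochastic games. *COLT*. arXiv:2204.03991.
- G. Farina, A. Kontogiannis, I. Panageas, V. Pollatos (2026). The complexity of computing coarse correlated equilibria in Markov games with a single controller. arXiv:2607.10897.
- J. Fearnley (2026). How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217.
- A. M. Fink (1964). Equilibrium in a stochastic $n$-person game. *J. Sci. Hiroshima Univ.* 28.
- B. Grimmer, H. Lu, P. Worah, V. Mirrokni (2023). The landscape of the proximal point method for nonconvex–nonconcave minimax optimization. *Math. Programming* 201.
- W. Hoeffding (1963). Probability inequalities for sums of bounded random variables. *JASA* 58.
- J. Hu, M. Wellman (2003). Nash Q-learning for general-sum stochastic games. *JMLR* 4.
- Y. Jin, V. Muthukumar, A. Sidford (2023). The complexity of infinite-horizon general-sum stochastic games. *ITCS*.
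- F. Kalogiannis, I. Anagnostides, I. Panageas, E.-V. Vlatakis-Gkaragkounis, V. Chatziafratis, S. Stavroulakis (2023). Efficiently computing Nash equilibria in adversarial team Markov games. *ICLR*.
- F. Kalogiannis, I. Panageas (2023). Zero-sum polymatrix Markov games: equilibrium collapse and efficient computation of Nash equilibria. arXiv:2305.14329.
- F. Kalogiannis, J. Yan, I. Panageas (2024). Learning equilibria in adversarial team Markov games: a nonconvex-hidden-concave min-max optimization problem. arXiv:2410.05673.
- M. Kearns, S. Singh (2002). Near-optimal reinforcement learning in polynomial time. *Machine Learning* 49.
- R. Lipton, E. Markakis, A. Mehta (2003). Playing large games using simple strategies. *EC*.
- C. Park, K. Zhang, A. Ozdaglar (2023). Multi-player zero-sum Markov games with networked separable interactions. arXiv:2307.09470.
- P. Rabinowitz (1986). *Minimax Methods in Critical Point Theory with Applications to Differential Equations*. AMS.
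- L. Schulman, U. Vazirani (2019). The duality gap for two-team zero-sum games. *Games Econ. Behav.* 115.
- L. Shapley (1953). Stochastic games. *PNAS* 39.
- A. Soleymani, G. Farina (2026). A quasipolynomial algorithm for $\ell_\infty$ contractions. arXiv:2610.30122.
- C. Viterbo (1992). Symplectic topology as the geometry of generating functions. *Math. Ann.* 292.
- B. von Stengel, D. Koller (1997). Team-maxmin equilibria. *Games Econ. Behav.* 21.
- M. Zinkevich, A. Greenwald, M. Littman (2005). Cyclic equilibria in Markov games. *NeurIPS*.

# Appendix

## A Further Related Work

### A.1 Team Games

Against a single adversary, a team strategy that is optimal in the min-max sense extends to a Nash equilibrium (von Stengel and Koller, 1997). The min-max value is therefore a selector in that case. This fails for two teams, whose duality gap was studied by Schulman and Vazirani (2019). PPAD-hardness of two-team games without states was proved by Anagnostides et al. (2026) and, for polymatrix games, independently by Bernasconi et al. (2026).

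### A.2 Reinforcement Learning

Nash Q-learning (Hu and Wellman, 2003) is known to converge under strong assumptions on the equilibria of all stage games it meets. Zinkevich, Greenwald and Littman (2005) showed that value iteration can cycle in general-sum games. Corollary 3.2 gives an equilibrium choice under which value iteration converges in every two-team zero-sum game.

Other positive results for many agents assume separable interactions together with restrictions on the transitions (Kalogiannis and Panageas, 2023; Park et al., 2023). For general rewards, stationary equilibria stay hard even when a single agent controls the transitions (Farina et al., 2026).

### A.3 Optimization

Soleymani and Farina (2026) gave a quasi-polynomial algorithm for $\ell_\infty$-contractions, and Fact 2.2 improves this to polynomial time. These algorithms apply to two-player zero-sum games through Shapley's operator. To our knowledge, no contraction whose fixed point yields a Nash equilibrium was known for two teams.

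## B Nonconvex–Nonconcave Min-Max Optimization

### B.1 Proof of Theorem 3.1

Let $\nabla f$ be $\ell$-Lipschitz on $\mathcal X\times\mathcal Y$, and fix $\mu>\ell$. For $w=(u,z)\in\mathbb R^d\times\mathbb R^{d'}$, define
$$G_w(x,y)=f(x,y)+\frac\mu2\|x-u\|^2-\frac\mu2\|y-z\|^2,\qquad F(w)=\min_{x\in\mathcal X}\max_{y\in\mathcal Y}G_w(x,y).$$
The function $G_w$ is strongly convex in $x$ and strongly concave in $y$. It therefore has a unique saddle point $p(w)\in\mathcal X\times\mathcal Y$, and $F(w)=G_w(p(w))$. With $\Phi=(\nabla_xf,-\nabla_yf)$, this point satisfies
$$\big\langle\Phi(p(w))+\mu(p(w)-w),\;q-p(w)\big\rangle\ge0\qquad\text{for all }q\in\mathcal X\times\mathcal Y.\tag{2}$$

**Lemma B.1** (The envelope). *The function $F$ is differentiable, its gradient is Lipschitz, and $\|\nabla F(w)\|=\mu\|w-p(w)\|$. If $\nabla F(w)=0$, then $w$ is a stationary point of $f$ and $F(w)=f(w)$.*

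*Proof.* Add (2) at $w$ with $q=p(w')$ to (2) at $w'$ with $q=p(w)$. Since $\Phi$ is $\ell$-Lipschitz, this gives
$$(\mu-\ell)\,\|p(w)-p(w')\|\le\mu\,\|w-w'\| .$$
Write $w'=(u',z')$, $p(w)=(x,y)$ and $p(w')=(x',y')$. The saddle inequalities give
$$G_{w'}(x',y)-G_w(x',y)\;\le\;F(w')-F(w)\;\le\;G_{w'}(x,y')-G_w(x,y').$$
The terms involving $f$ cancel in both bounds. Because $p$ is Lipschitz, each bound equals
$$\mu\langle u-x,u'-u\rangle+\mu\langle y-z,z'-z\rangle+O(\|w'-w\|^2).$$
Hence $\nabla F(w)=\mu(u-x,\,y-z)$, which is Lipschitz in $w$ and has the stated norm.

If this gradient vanishes, then $w=p(w)$. Inequality (2) then becomes Definition 2.1, and $F(w)=G_w(w)=f(w)$. ∎

Let $\mathcal H$ be the family of continuous maps $h=(h_1,h_2):\mathbb R^{d'}\to\mathbb R^d\times\mathbb R^{d'}$ with $\sup_z\|h_2(z)-z\|<\infty$. This family does not depend on $f$. Define
$$c_\mu(f)=\inf_{h\in\mathcal H}\;\sup_{z\in\mathbb R^{d'}}F(h(z)).$$

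**Lemma B.2** (Bounds). *We have $\max_y\min_xf\le c_\mu(f)\le\min_x\max_yf$.*

*Proof.* For $x_0\in\mathcal X$, the map $z\mapsto(x_0,z)$ belongs to $\mathcal H$, and $F(x_0,z)\le\max_yf(x_0,y)$ for all $z$. This proves the upper bound.

For the lower bound, fix $h\in\mathcal H$ and $y_0\in\mathcal Y$. The map $z\mapsto y_0+z-h_2(z)$ is continuous and has bounded range, so it has a fixed point $z$ by Brouwer's theorem. At this point $h_2(z)=y_0$. Therefore
$$F(h(z))\ge\min_xG_{h(z)}(x,y_0)\ge\min_xf(x,y_0).\qquad∎$$

**Lemma B.3** (Criticality). *The number $c=c_\mu(f)$ is the value of $f$ at a stationary point.*

*Proof.* By Lemma B.1, it suffices to find $w$ with $\nabla F(w)=0$ and $F(w)=c$. Suppose there is none. Then there is $\kappa>0$ such that
$$|F(w)-c|\le\kappa\quad\Longrightarrow\quad\|\nabla F(w)\|\ge\kappa.\tag{3}$$
Indeed, otherwise some sequence has $F(w_j)\to c$ and $\|w_j-p(w_j)\|\to0$. It is bounded because $p(w_j)\in\mathcal X\times\mathcal Y$, and any accumulation point is a critical point at level $c$.

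Let $\Lambda>0$ be a Lipschitz constant of $\nabla F$, and define
$$D(w)=w-t(w)\nabla F(w),\qquad t(w)=\frac{\kappa}{\Lambda\max\{\kappa,\|\nabla F(w)\|\}}.$$
The map $D$ is continuous and moves each point by at most $\kappa/\Lambda$. Hence $D\circ h\in\mathcal H$ whenever $h\in\mathcal H$. Since $t(w)\le1/\Lambda$, the descent lemma gives
$$F(D(w))\le F(w)-\tfrac12\,t(w)\,\|\nabla F(w)\|^2 .$$
So $D$ never increases $F$. By (3), it decreases $F$ by at least $\kappa^2/(2\Lambda)$ wherever $|F-c|\le\kappa$.

Put $\theta=\min\{\kappa,\kappa^2/(4\Lambda)\}$ and choose $h\in\mathcal H$ with $\sup_zF(h(z))\le c+\theta$. Consider any $z$.

- If $F(h(z))\ge c-\kappa$, then $F(D(h(z)))\le c+\theta-2\theta=c-\theta$.
- Otherwise, $F(D(h(z)))<c-\kappa\le c-\theta$.

Thus $\sup_zF(D(h(z)))\le c-\theta$, which contradicts the definition of $c$. ∎

To finish the proof of Theorem 3.1, set
$$\mathrm{val}(f)=\limsup_{\mu\to\infty}c_\mu(f).$$
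The stationary points of $f$ form a compact set, so their values form a closed set. Item 1 therefore follows from Lemma B.3, and item 4 follows from Lemma B.2.

For each $\mu$, the envelope $F$ is pointwise monotone in $f$, and it shifts by $t$ when $f$ does. Because $\mathcal H$ is fixed, the same holds for $c_\mu$, and hence for $\mathrm{val}$. This proves items 2 and 3. ∎

### B.2 The Classical Values Are Not Selectors

**Example B.1.** Take two minimizers and two maximizers, each with actions $\pm1$. Identify a mixed strategy with its mean in $[-1,1]$, and let
$$f=x_1y_1-\tfrac12x_1x_2+\tfrac14y_1y_2 .$$

We have $\max_yf=|x_1|-\frac12x_1x_2+\frac14$, so the min-max value is $\frac14$. Similarly $\min_xf=-|y_1|+\frac14y_1y_2-\frac12$, so the max-min value is $-\frac12$. With correlation, each team guarantees $-\frac14$ by mixing $(1,1)$ and $(-1,-1)$ equally.

However, every Nash equilibrium has payoff $0$. Suppose that $x_1>0$ at an equilibrium. Then $x_2=1$, and optimality of $x_1$ forces $y_1\le\frac12$. Optimality of $y_1$ then forces $x_1+y_2/4\le0$, so $y_2<0$ and hence $y_1\le0$. This gives $x_1=1$, contradicting $x_1+y_2/4\le0$. By symmetry, $x_1=0$.

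If now $y_1>0$, then $y_2=1$, so $y_1=1$, and so $x_1=-1$, a contradiction. By symmetry $y_1=0$, and the payoff is $0$.

## C Two-Team Zero-Sum Markov Games

### C.1 From Stage Games to Markov Games

*Proof of Lemma 2.1.* Along every trajectory,
$$\sum_{h\ge0}\gamma^hr(s_h,a_h)-v(s_0)=\sum_{h\ge0}\gamma^h\big[r(s_h,a_h)+\gamma v(s_{h+1})-v(s_h)\big].$$
Condition the $h$-th bracket on the history up to $s_h$. Under $\pi$, its expectation is $Q^v_{s_h}(\pi(s_h))-v(s_h)$, which lies in $[-\delta,\delta]$. If one maximizer deviates, the expectation is at most $2\delta$. If one minimizer deviates, it is at least $-2\delta$. Summing over $h$ gives both claims. ∎

*Proof of Corollary 3.2.* The tensor $Q_s^v$ is monotone in $v$, and $\|Q_s^v-Q_s^{v'}\|_\infty\le\gamma\|v-v'\|_\infty$. Together with (1), this gives the three properties of $T$.

Let $v^*$ be the fixed point. By the definition of a selector, each pair $(Q_s^{v^*},v^*(s))$ has a $0$-witness. Now apply Lemma 2.1. ∎

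### C.2 Evaluating a Selector

Let $E(Q)$ be the set of Nash equilibrium payoffs of $Q$.

**Lemma C.1.** *The set $E(Q)$ is finite for every $Q$.*

*Proof.* Fix a support for each agent. The equilibria with exactly these supports form a semialgebraic set. By Fact 2.1(b), it suffices to show that $\frac{d}{dt}Q(p(t))=0$ along any $C^1$ path $p(t)$ in this set. We have
$$\frac{d}{dt}Q(p(t))=\sum_i\sum_{b\in\mathcal A_i}\dot p_i(b)\,Q(b,p_{-i}).$$
The vector $\dot p_i$ sums to zero and vanishes off the support of agent $i$. On that support, $Q(b,p_{-i})$ does not depend on $b$, because $p$ is an equilibrium. So every inner sum is zero. ∎

**Lemma C.2** (An explicit selector). *Given the teams and the action sets, one can compute a quantifier-free formula for the set $\{(Q,w):w\le\sigma(Q)\}$, for some selector $\sigma$.*

*Proof.* The set $E=\{(Q,w):w\in E(Q)\}$ has a first-order definition. Apply Fact 2.1(c) to it. By Lemma C.1, $E$ contains no band, so over each cell $U$ it is a finite union of graphs of functions $\xi_{U,j}$. Call a function a *candidate* if it is obtained by choosing one of these graphs over each cell. There are finitely many candidates, and we have a formula for each.

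The selector given by Theorem 3.1 is continuous by (1), and its graph lies in $E$. On a cell $U$, the sets where it agrees with the various $\xi_{U,j}$ are disjoint, relatively closed, and cover $U$. Since $U$ is connected, one of them is all of $U$. Hence this selector is a candidate.

For each candidate, monotonicity and commutation with constants are first-order sentences. By Fact 2.1(a) we can test all candidates, and at least one passes. A candidate that passes is a selector, and eliminating quantifiers gives the required formula. ∎

Fix this selector $\sigma$. For a given $N$ there are only finitely many choices of teams and action sets. So the construction takes time bounded by a computable function of $N$.

Below, a computation is *efficient* if its running time is a computable function of $N$ times a fixed polynomial in the input length. Evaluating a quantifier-free formula that depends only on the teams and action sets at a rational point is efficient.

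The selector may take irrational values. The next lemma replaces it by a rational map without losing the contraction property. It uses the standard piecewise linear interpolation on the Freudenthal–Kuhn triangulation.

**Lemma C.3** (Rounding). *For every rational $\eta>0$ there is a piecewise linear map $\sigma_\eta:\mathbb R^{\mathcal A}\to\mathbb R$ that is monotone, commutes with adding constants, satisfies (1), and is within $2\eta$ of $\sigma$. Given rational $Q$ and $\eta$, the number $\sigma_\eta(Q)$ is rational, has polynomial length, and can be computed efficiently.*

*Proof.* For $q\in\eta\mathbb Z^{\mathcal A}$, put $\varphi(q)=\eta\lfloor\sigma(q)/\eta\rfloor$. This function is monotone, $\varphi(0)=0$, and $\varphi(q+\eta\mathbf 1)=\varphi(q)+\eta$. It can be computed efficiently by binary search, using Lemma C.2 and (1). Define
$$\psi_Q(t)=\varphi\big(\eta\lfloor Q/\eta+t\mathbf 1\rfloor\big),\qquad\sigma_\eta(Q)=\int_0^1\psi_Q(t)\,dt .$$

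Monotonicity of $\sigma_\eta$ is immediate. Since $\psi_Q(t+1)=\psi_Q(t)+\eta$, for every real $b$ we have
$$\sigma_\eta(Q+b\mathbf 1)=\int_{b/\eta}^{b/\eta+1}\psi_Q(t)\,dt=\sigma_\eta(Q)+b .$$
Together with $\sigma_\eta(0)=0$, these two properties imply (1) for $\sigma_\eta$.

For $t\in[0,1]$, the argument of $\varphi$ is within $\eta$ of $Q$ in $\ell_\infty$. Also $|\varphi-\sigma|\le\eta$ on the grid. Hence $|\sigma_\eta-\sigma|\le2\eta$.

Finally, $\psi_Q$ is a step function on $[0,1]$ whose jumps can occur only at the points $1-\mathrm{frac}(Q(a)/\eta)$. The integral is therefore a sum of at most $N+1$ explicit rational terms, and it is piecewise linear in $Q$. ∎

**Lemma C.4** (Finding a witness). *Given rational $Q\in[0,R]^{\mathcal A}$, $w$ and $\delta>0$ with $|\sigma(Q)-w|\le\delta/2$, a rational $\delta$-witness for $(Q,w)$ can be computed efficiently.*

*Proof.* For a box $B\subset[0,1]^M$, consider the statement that $B$ contains an exact Nash equilibrium $p$ of $Q$ with $|Q(p)-w|\le\delta/2$. This is a first-order formula in $Q$, $w$, $\delta$ and the endpoints of $B$, and we eliminate its quantifiers once.

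The statement holds for $B=[0,1]^M$. If it holds for a box, it holds for at least one half of that box. By repeated halving we reach a box for which it holds and whose sides have length at most $\zeta=\delta/(2RM)$. Let $p$ be a corresponding equilibrium.

Take the lower corner of this box and, for each agent, add the missing probability to its first action. This gives a rational profile $\hat p$. The total variation distances between $\hat p_i$ and $p_i$ sum to at most $M\zeta$. So the expected payoff, and the payoff of each unilateral deviation, change by at most $RM\zeta=\delta/2$. Hence $\hat p$ is a $\delta$-witness. ∎

### C.3 Proof of Theorem 3.3

We may assume that $\epsilon$ is a power of $2$. Put $\delta=\epsilon/(3R)$ and $\eta=\delta/8$, and define
$$(T_\eta v)(s)=\sigma_\eta(Q_s^v).$$
By Lemma C.3, $T_\eta$ maps $[0,R]^{\mathcal S}$ into itself and is a $\gamma$-contraction in $\ell_\infty$. It can be evaluated exactly and efficiently at rational points.

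Apply Fact 2.2 to the map $u\mapsto T_\eta(Ru)/R$, with $\theta=\delta/(4R)$. This gives a rational $v\in[0,R]^{\mathcal S}$ with $\|T_\eta v-v\|_\infty\le\delta/4$. The contraction factor and the accuracy have encodings of length polynomial in $|\Gamma|$ and $\log(1/\epsilon)$, so this step is efficient.

At every state $s$,
$$|\sigma(Q_s^v)-v(s)|\le2\eta+\delta/4=\delta/2 .$$
Lemma C.4 gives a rational $\delta$-witness $\pi(s)$ for $(Q_s^v,v(s))$. By Lemma 2.1, $\pi$ is a $3\delta R$-MPE, and $3\delta R=\epsilon$. ∎

**Remark C.1.** To avoid Fact 2.2, iterate $T_\eta$ from $0$, rounding each coordinate down to a multiple of $\delta/(16R)$. After $j$ steps, the distance to the fixed point of $T_\eta$ is at most $\gamma^jR+\delta/16$. So $O(R\log(R/\delta))$ steps give a vector $v$ as required above.

### C.4 Analysis of Value Descent: Proof of Theorem 3.4

We use the sampling argument of Lipton, Markakis and Mehta (2003) and Babichenko, Barman and Peretz (2014), in a form that also preserves the payoff.

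**Lemma C.5** (Sampling). *Let $Q\in[0,R]^{\mathcal A}$, let $p$ be a Nash equilibrium of $Q$, and suppose $2k\delta^2/R^2>\ln(2M+2)$. Then some $k$-uniform $\hat p$ is a $2\delta$-Nash equilibrium of $Q$ with $|Q(\hat p)-Q(p)|\le\delta$.*

*Proof.* Each agent $i$ draws actions $a_i^l\sim p_i$ for $l\in\mathbb Z_k$, all independently. Let $\hat p_i$ be their empirical distribution. For any tensor $J\in[0,R]^{\mathcal A}$,
$$J(\hat p)=\frac1{k^n}\sum_{t\in\mathbb Z_k^n}Z_t,\qquad Z_t=\frac1k\sum_{l\in\mathbb Z_k}J\big(a_1^{l+t_1},\dots,a_n^{l+t_n}\big).$$
Each $Z_t$ is an average of $k$ independent variables in $[0,R]$ with mean $J(p)$. By Jensen's inequality, Hoeffding's bound on the moment generating function of $Z_t$ also holds for $J(\hat p)$, as in Hoeffding (1963). Therefore
$$\Pr\big[|J(\hat p)-J(p)|>\delta\big]\le2\exp(-2k\delta^2/R^2).$$

Apply this to $Q$ and to the $M$ tensors $a\mapsto Q(b,a_{-i})$ with $b\in\mathcal A_i$. By a union bound, with positive probability all $M+1$ expectations change by at most $\delta$. Any such $\hat p$ has the required properties. ∎

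The parameters of Algorithm 1 satisfy the hypothesis of Lemma C.5, because $2\delta^2/R^2=\epsilon^2(1-\gamma)^4/18$. Let $T$ be the operator of Corollary 3.2 for any selector. We claim that throughout the run,
$$Tv\le v\le R\mathbf 1.\tag{4}$$

First note that (4) implies $v\ge0$. Indeed, at a state $s$ that minimizes $v$, (1) gives $v(s)\ge(Tv)(s)\ge\gamma v(s)$. In particular, all stage games have entries in $[0,R]$.

The invariant holds initially, since $T$ maps $[0,R]^{\mathcal S}$ into itself. Suppose it holds and the algorithm decrements state $s$.

If $(Tv)(s)>v(s)-\delta$, then by (4) the game $Q_s^v$ has an exact equilibrium whose payoff $(Tv)(s)$ is within $\delta$ of $v(s)$. Lemma C.5 would then give a $k$-uniform $2\delta$-witness for $(Q_s^v,v(s))$, and $s$ would not have been chosen.

Hence $(Tv)(s)\le v(s)-\delta$, so the new vector $v'$ satisfies $Tv\le v'$. Since $v'\le v$ and $T$ is monotone,
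$$Tv'\le Tv\le v'.$$
This proves (4).

Each coordinate starts at $R$ and stays nonnegative. So there are at most $SR/\delta=6S/(\epsilon(1-\gamma)^2)$ decrements. On termination, Lemma 2.1 shows that the output is a $6\delta R$-MPE, and $6\delta R=\epsilon$.

Agent $i$ has at most $\min\{|\mathcal A_i|^k,(k+1)^{|\mathcal A_i|}\}$ strategies that are $k$-uniform. Each test in step 3 therefore enumerates at most $\min\{N^k,(k+1)^M\}$ profiles per state, and each profile is checked in polynomial time. ∎

### C.5 Proof of Theorem 3.5

**Number of episodes.** Call an episode *fruitful* if it plays a pair that was unknown when the episode began. There are at most $SNK$ fruitful episodes. They divide the run into at most $SNK+1$ phases of at most $L$ episodes each. Within a phase, $\hat\Gamma$ and the exploring policy do not change. Substituting the parameters into $(SNK+1)L$ gives the stated bound. The bound on the running time follows, since each episode needs one backward induction.

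**Two good events.** The first $K$ successors of a pair can be viewed as independent samples drawn in advance. By Hoeffding's inequality and a union bound over subsets of $\mathcal S$, their empirical distribution is more than $\tau/H$ from the true one in total variation with probability at most
$$2^S\exp(-2K\tau^2/H^2)\le\beta/(2SN).$$
So with probability at least $1-\beta/2$, every known pair is estimated to within $\tau/H$.

Next, consider a phase whose exploring policy is fruitful with probability greater than $\tau$. It produces $L$ unfruitful episodes in a row with probability at most $e^{-\tau L}\le\beta/(2(SNK+1))$. So with probability at least $1-\beta/2$, the final exploring policy $\pi^\circ$ is fruitful with probability at most $\tau$.

Assume from now on that both events hold.

**Comparing the two games.** Let $\pi$ be any joint policy, possibly history-dependent. Let $e(\pi)$ and $\hat e(\pi)$ be the probabilities that it plays an unknown pair within $H$ steps in $\Gamma$ and in the final $\hat\Gamma$, starting from $\rho$.

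Run $\pi$ in both games from the same initial state, coupling the transitions optimally at known pairs. The probability that the runs separate within $H$ steps, before an unknown pair is played, is at most $H\cdot\tau/H=\tau$. Thus $|e(\pi)-\hat e(\pi)|\le\tau$. Since $\pi^\circ$ maximizes $\hat e$,
$$\hat e(\pi)\le\hat e(\pi^\circ)\le e(\pi^\circ)+\tau\le2\tau .$$

With probability at least $1-3\tau$, the two runs therefore coincide for $H$ steps and use only known pairs. In that case they collect the same first $H$ rewards. Since $\gamma^H\le\tau$,
$$|V_\rho(\pi)-\hat V_\rho(\pi)|\le(3\tau+\gamma^H)R\le4\tau R=\epsilon/4 .$$

This holds for the output profile and for every unilateral deviation from it. The output is an $\epsilon/2$-MPE of $\hat\Gamma$ by Theorem 3.4, so it is an $\epsilon$-NE of $\Gamma$. ∎

## D The Dichotomy: Proof of Theorem 4.1

**The case $\dim W\le1$.** If $W=\{0\}$, every profile is an equilibrium. Otherwise $W$ is spanned by a rational vector $\omega$ with $\|\omega\|_\infty=1$, and $r_i=\omega_i\bar r$ for a function $\bar r$ with values in $[-1,1]$.

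Fix an action for each agent with $\omega_i=0$. Let the agents with $\omega_i>0$ be maximizers and those with $\omega_i<0$ be minimizers, with reward $r=(1+\bar r)/2$. Agent $i$'s gain from a deviation in the original game is $2|\omega_i|$ times its gain in this two-team game. So an $\epsilon/2$-MPE of the two-team game is an $\epsilon$-MPE of the original. Since $N\le A^n$ is bounded, Theorem 3.3 finds one in polynomial time.

**The case $\dim W\ge2$.** We use Theorem 3.1 of Daskalakis, Golowich and Zhang (2023), whose construction has binary actions. It gives a constant $\epsilon_0>0$ such that computing a stationary $\epsilon_0$-MPE is PPAD-hard for two agents with two actions each, rewards in $[-1,1]$, and $\gamma=1/2$.

Since $\dim W\ge2$, there are coordinates $i\ne j$ such that the projection of $W$ onto them is all of $\mathbb R^2$. Choose a rational linear right inverse $\iota:\mathbb R^2\to W$ of this projection. Choose a rational $b>0$ with $b\,\iota([-1,1]^2)\subset[-1,1]^n$.

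Given a hard instance with rewards $(r_1',r_2')$, let agents $i$ and $j$ play the roles of its two agents. Let the actions of all other agents have no effect, and use the reward vector $b\,\iota(r_1',r_2')$. This is an instance of $\mathrm{MPE}(W)$ in which agents $i$ and $j$ receive $br_1'$ and $br_2'$. Any stationary $b\epsilon_0$-MPE of it restricts to an $\epsilon_0$-MPE of the hard instance. ∎
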